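# On Arithmetic Groups with Non-Free Congruence Kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the congruence kernel of an arithmetic lattice of the simplest type in $\mathrm{SU}(n,1)$ is a free profinite group only for $n=1$. For $n\ge 2$, each of its open subgroups has cohomological $p$-dimension at least $n$, for almost every prime $p$. Thus Melnikov's theorem on the modular group does not extend to all rank one arithmetic lattices with infinite congruence kernel.

*2020 Mathematics Subject Classification.* Primary 20H05, 20E18, 11F75; Secondary 11G18, 22E40.

*Key words and phrases:* congruence kernel, free profinite group, embedding problem, cohomological dimension, ball quotient, Hecke operator.

## §1: Introduction.

In this paper we exhibit arithmetic lattices whose congruence kernels are infinite but are not free as profinite groups. Let $\Gamma$ be an arithmetic subgroup of an absolutely simple, simply connected group over a number field. Its *congruence kernel* is the kernel of the map from the profinite completion $\hat\Gamma$ to the congruence completion $\bar\Gamma$. In the form given to it in [BMS] and [Se1], the congruence subgroup problem asks for the determination of this kernel. Serre conjectured that it is finite in higher rank and infinite in rank one (see [PrR] for a survey). So in rank one the problem is to describe an infinite profinite group.

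The first such description was given by Melnikov [Me], who showed that the congruence kernel of $\mathrm{SL}_2(\mathbb Z)$ is the free profinite group $\hat F_\omega$ of countable rank. Zalesskii obtained the same answer for all arithmetic lattices in $\mathrm{SL}_2(\mathbb R)$ [Za1], and it holds again for arithmetic lattices in $p$-adic groups of rank one [MPSZ]. The partial results in higher dimensions point the same way. The congruence kernel of a Bianchi group contains $\hat F_\omega$ [Lu], and Question 3 of [GJPZ] asks whether the kernel of every arithmetic Kleinian group is $\hat F_\omega$. For standard arithmetic lattices in $\mathrm{SO}(n,1)$, all finitely generated pro-$p$ subgroups of the kernel are free pro-$p$ groups [Za2, Theorem 1.6].

These results raise the question of whether the congruence kernel of a rank one arithmetic lattice in characteristic zero is free whenever it is infinite. We answer this in the negative. Consider the lattices in $\mathrm{SU}(n,1)$ of the *simplest type*, i.e. those defined by hermitian forms over CM fields. They include the Picard modular groups, as well as cocompact lattices in every dimension, and their congruence kernels are infinite by [Ka] and [Sh]. In Theorem 5.2 we show that the kernel is free if and only if $n=1$. For $n\ge2$ it is not even virtually projective: its open subgroups have cohomological $p$-dimension at least $n$ for almost all $p$. There is also an explicit embedding problem, involving a group of order $p^3$, that has no weak solution. To our knowledge, no infinite congruence kernel of a rank one lattice in characteristic zero was previously known to have cohomological dimension greater than one. The corresponding question for $\mathrm{SO}(n,1)$ with $n\ge3$, including that of [GJPZ], is not settled here.

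Our approach is to find a cup product of $n$ classes of degree one that stays non-zero modulo $p$ on *every* congruence subgroup. Cup products of degree one classes were used by Stover and Toledo [ST] to study central extensions, and by Stover [St] to prove non-vanishing theorems for the cohomology of $\hat\Gamma$. But a class on $\hat\Gamma$ can die on the congruence kernel, as the fundamental class of a surface group does. Moreover, infinitely many primes contribute congruence covers of degree divisible by $p$. We control all of these covers at once by a single Hecke operator $\Delta$ at an auxiliary prime. A vanishing theorem of Yang and Zhu [YZ], which extends results of Boyer, Caraiani–Scholze and Koshikawa, implies that every class of degree $n$ that dies in a congruence cover is killed by a power of $\Delta$. On the other hand, Oh's bound on matrix coefficients [Oh] shows that the $n$-th tensor power of the space of holomorphic $1$-forms is tempered at the auxiliary prime, so that $\Delta$ is injective there. The number of factors needed for temperedness is the same as the number of holomorphic $1$-forms that can be multiplied on the $n$-ball, and this produces the desired class.

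Section 2 recalls some notions about profinite groups and reduces the problem to a statement about discrete groups. Section 3 defines the Hecke operator and proves its injectivity on tensor powers (Proposition 3.1). Section 4 concerns ball quotients. It constructs a cup product that no power of $\Delta$ kills (Proposition 4.3), and shows that $\Delta$ is nilpotent on the classes that die (Proposition 4.5). These are combined in Section 5 to give the main results.

## Section 2. Profinite groups.

Homomorphisms and cochains on profinite groups are taken to be continuous. For a profinite group $\Pi$ and a prime $p$, we write $\mathrm{cd}_p\,\Pi$ for the cohomological $p$-dimension. A *finite embedding problem* for $\Pi$ consists of surjections $\alpha:\Pi\to A$ and $f:B\to A$ with $B$ finite. A *weak solution* is a homomorphism $\beta:\Pi\to B$ with $f\circ\beta=\alpha$. The group $\Pi$ is *projective* if weak solutions always exist; equivalently, if $\mathrm{cd}_p\,\Pi\le1$ for all $p$. Free profinite groups and their closed subgroups are projective. See [RZ, Chapter 7] for these facts.

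Given homomorphisms $a_1,\dots,a_n$ from a group to $\mathbb Z$ or to $\mathbb Z_p$, we write $a_1\cup\dots\cup a_n$ also for the cup product of their reductions modulo $p^r$. Let $\mathrm{Heis}_p$ be the group of upper triangular unipotent $3\times3$ matrices over $\mathbb F_p$. It maps onto $\mathbb F_p^2$ by taking the two entries just above the diagonal.

**Lemma 2.1.** *Let $p$ be an odd prime, let $n\ge2$, and let $a_1,\dots,a_n:\Pi\to\mathbb Z_p$ be homomorphisms from a profinite group. Assume that $x=a_1\cup\dots\cup a_n$ has order $p^r$ in $H^n(\Pi,\mathbb Z/p^r)$ for every $r\ge1$.*

*a) Every open subgroup $U\subset\Pi$ satisfies $\mathrm{cd}_p\,U\ge n$.*

*b) The map $(a_1,a_2):\Pi\to\mathbb F_p^2$ is surjective, and the embedding problem given by this map and $\mathrm{Heis}_p\to\mathbb F_p^2$ has no weak solution.*

*Proof.* a) Choose $r$ such that $p^r$ does not divide $(\Pi:U)$. Then $\mathrm{cor}(\mathrm{res}\,x)=(\Pi:U)\,x$ is non-zero. Hence $H^n(U,\mathbb Z/p^r)\ne0$.

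b) Taking $r=1$ shows that $a_1\cup a_2\ne0$ in $H^2(\Pi,\mathbb F_p)$. Since $p$ is odd, the cup product on $H^1$ is alternating. So $a_1,a_2$ are linearly independent modulo $p$, which gives surjectivity. The upper right entry $b$ of a weak solution would satisfy $b(\sigma\tau)=b(\sigma)+b(\tau)+a_1(\sigma)a_2(\tau)$. Then $a_1\cup a_2$ would be a coboundary, a contradiction. ∎

The hypothesis of Lemma 2.1 can be checked on discrete groups, without knowing whether their cohomology agrees with that of their completions.

**Lemma 2.2.** *Let $\Gamma$ be a group, let $\{\Gamma_j\}$ be a downward directed family of subgroups of finite index, and let $C$ be the intersection of their closures in $\hat\Gamma$. Let $a_1,\dots,a_n:\Gamma\to\mathbb Z$ be homomorphisms, and extend them to maps $\hat\Gamma\to\mathbb Z_p$. If $x=a_1\cup\dots\cup a_n$ has order $p^r$ in $H^n(\Gamma_j,\mathbb Z/p^r)$ for every $j$, then it has order $p^r$ in $H^n(C,\mathbb Z/p^r)$.*

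*Proof.* The closure of $\Gamma_j$ is its profinite completion $\hat\Gamma_j$, and
$$H^n(C,\mathbb Z/p^r)=\varinjlim_j H^n(\hat\Gamma_j,\mathbb Z/p^r)$$
by [Se2, I, §2.2, Proposition 8]. So if $p^{r-1}x$ vanishes on $C$, then it vanishes on some $\hat\Gamma_j$, and hence on $\Gamma_j$. ∎

## Section 3. Hecke operators.

In this section we fix an integer $n\ge2$ and a prime $q$. Let $\mathcal G=\mathrm{SL}_{n+1}(\mathbb Q_q)$ and $\mathcal K=\mathrm{SL}_{n+1}(\mathbb Z_q)$. The double cosets of $\mathcal K$ in $\mathcal G$ are represented by the matrices $t_\lambda=\mathrm{diag}(q^{\lambda_1},\dots,q^{\lambda_{n+1}})$, where $\lambda_1\ge\dots\ge\lambda_{n+1}$ and $\sum\lambda_i=0$. Let $\mathcal H$ be the Hecke algebra of $(\mathcal G,\mathcal K)$ with coefficients in $\mathbb Z[1/q]$.

The Satake transform $f\mapsto\hat f$ identifies $\mathcal H$ with the ring of symmetric Laurent polynomials in $z_1,\dots,z_{n+1}$ over $\mathbb Z[1/q]$ that are homogeneous of degree zero [Gr, §3]. (No square root of $q$ is needed, because $\mathcal G$ is simply connected.) Sending the double coset of $t_\lambda$ to its double coset under $\mathrm{GL}_{n+1}(\mathbb Z_q)$ embeds $\mathcal H$ in the spherical Hecke algebra of $\mathrm{GL}_{n+1}(\mathbb Q_q)$, compatibly with Satake transforms. These two double cosets have a common set of left coset representatives.

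Define $\Delta_0\in\mathcal H$ by
$$\hat\Delta_0=\prod_{i\ne j}\bigl(1-q\,z_i/z_j\bigr).$$
This polynomial has real coefficients and is unchanged when all the $z_i$ are inverted. So $\Delta_0$ is invariant under $g\mapsto g^{-1}$, and it acts as a symmetric operator on the $\mathcal K$-fixed vectors of any representation with an invariant inner product. In particular, it will not matter whether Hecke operators are written on the left or on the right. Also, $\Delta_0$ acts as zero on the trivial representation, whose Satake parameter is $(q^{n/2},q^{n/2-1},\dots,q^{-n/2})$.

**Proposition 3.1.** *Let $\pi$ be a unitary representation of $\mathcal G$ with no non-zero invariant vector. Then $\Delta_0$ is injective on the $\mathcal K$-fixed vectors of the Hilbert space tensor power $\pi^{\otimes n}$.*

*Proof.* For $\lambda$ as above, put
$$s(\lambda)=\sum_{i\le (n+1)/2}(\lambda_i-\lambda_{n+2-i}).$$
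We apply [Oh, Theorem 1.1] to the strongly orthogonal roots $e_i-e_{n+2-i}$. It says that if $u,u'$ are $\mathcal K$-finite vectors of $\pi$ and $\varepsilon>0$, then there is a constant $c$ such that
$$|\langle\pi(g)u,u'\rangle|\le c\,q^{-(1/2-\varepsilon)s(\lambda)}$$
for all $\lambda$ and all $g\in\mathcal Kt_\lambda\mathcal K$. The volume of $\mathcal Kt_\lambda\mathcal K$ is at most a constant times $q^{d(\lambda)}$, where
$$d(\lambda)=\sum_{i<j}(\lambda_i-\lambda_j)=\sum_{i\le (n+1)/2}(n+2-2i)(\lambda_i-\lambda_{n+2-i})\le n\,s(\lambda).$$
Let $\phi$ be a product of $n$ such matrix coefficients, and let $t>2$. Then $\int_{\mathcal G}|\phi|^t$ is bounded by a constant times
$$\sum_\lambda q^{\,n\,s(\lambda)\,(1-t(1/2-\varepsilon))}.$$
This sum converges when $\varepsilon$ is small, since the number of $\lambda$ with $s(\lambda)\le s$ grows polynomially in $s$. Thus $\pi^{\otimes n}$ has a dense subspace of vectors whose matrix coefficients lie in $L^t(\mathcal G)$ for all $t>2$. By [CHH, Theorem 1], such a representation is tempered; i.e. it is weakly contained in the regular representation.

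Consequently the norm of any $f\in\mathcal H\otimes\mathbb C$ on $\pi^{\otimes n}$ is at most its norm on $L^2(\mathcal G)$. By the spherical Plancherel theorem [Ma, Chapter V], the latter norm is the maximum of $|\hat f|$ on the torus $|z_1|=\dots=|z_{n+1}|=1$. On this torus,
$$\hat\Delta_0=\prod_{i<j}|1-q\,z_i/z_j|^2\ge(q-1)^{n(n+1)}\ge1.$$
Let $M$ be the maximum of $\hat\Delta_0$ there. Then $M-\Delta_0$ has norm at most $M-1$ on the $\mathcal K$-fixed vectors of $\pi^{\otimes n}$. So $\Delta_0$ is injective on them. ∎

## Section 4. Ball quotients.

Let $F$ be a totally real number field, and let $E$ be a totally imaginary quadratic extension of $F$. Let $V$ be a hermitian space of dimension $n+1$ over $E$ that has signature $(n,1)$ at one real place of $F$ and is definite at the others. Put $G=\mathrm{SU}(V)$ and $H=\mathrm U(V)$, viewed as algebraic groups over $F$. Then $G(F)\subset\mathrm{SU}(n,1)$ acts on the unit ball $\mathbb B\subset\mathbb C^n$. The arithmetic subgroups of $G(F)$ are the lattices of the *simplest type*. Since $G$ is simply connected, it satisfies weak approximation, and it satisfies strong approximation away from any place at which it is non-compact [PlR, Theorems 7.8 and 7.12].

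Fix an $\mathcal O_E$-lattice $\Lambda\subset V$, and let $\mathbb A_f$ be the ring of finite adeles of $F$. For $N\ge1$, let $L(N)\subset H(\mathbb A_f)$ be the group of elements that preserve $\Lambda\otimes\hat{\mathbb Z}$ and act trivially on $\Lambda/N\Lambda$. Put
$$K(N)=L(N)\cap G(\mathbb A_f),\qquad\Gamma(N)=G(F)\cap K(N),\qquad X(N)=\Gamma(N)\backslash\mathbb B.$$
The congruence kernel $C$ of $G$ is the intersection of the closures of the groups $\Gamma(N)$ in the profinite completion of $\Gamma(1)$. The congruence kernel of any arithmetic subgroup of $G(F)$ is an open subgroup of $C$, and it equals $C$ for a congruence subgroup.

For the rest of this section we assume that $n\ge2$, and that all levels $N$ are at least $3$. Then $L(N)$ is neat, and $X(N)$ is a smooth quasi-projective variety whose cohomology is that of $\Gamma(N)$. Moreover $H(F)\cap L(N)=\Gamma(N)$. Indeed, the determinant of an element of this group is a unit of $E$ all of whose conjugates have absolute value $1$. So it is a root of unity congruent to $1$ modulo $N$, and hence equals $1$.

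Let $\bar X(N)$ be the smooth projective toroidal compactification of $X(N)$ [AMRT]. Its boundary is a disjoint union, possibly empty, of abelian varieties of dimension $n-1$ with negative normal bundles. We regard holomorphic $k$-forms on $\bar X(N)$ as forms on $\mathbb B$, and let $\mathcal A^k$ be the union of these spaces of forms over all $N$. These forms are closed, and a non-zero holomorphic $k$-form on $\bar X(N)$ has a non-zero class in $H^k(X(N),\mathbb C)$ [De, 3.2.13 and 3.2.14]. Hence the $\Gamma(N)$-invariant elements of $\mathcal A^k$ inject into $H^k(\Gamma(N),\mathbb C)$, and so they form a finite dimensional space.

Holomorphic forms on smooth projective varieties pull back under rational maps. So $G(F)$ acts on $\mathcal A^k$, by $\gamma\alpha=(\gamma^{-1})^*\alpha$. By strong approximation this extends uniquely to a smooth action of $G(\mathbb A_f)$. Namely, if $\alpha$ is fixed by $\Gamma(N)$, then $g\alpha=\gamma\alpha$ for any $\gamma\in G(F)\cap gK(N)$. The wedge product is equivariant for this action.

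**Lemma 4.1.** *a) The space $\mathcal A^1$ is non-zero.*

*b) The spaces $\mathcal A^1$ and $\mathcal A^n$ have $G(\mathbb A_f)$-invariant inner products.*

*c) If $v$ is a finite place of $F$, then the Hilbert space completion of $\mathcal A^1$ has no non-zero $G(F_v)$-invariant vector.*

*Proof.* a) By the theorem of Kazhdan and Shimura ([Ka], [Sh]; see also [BW, Chapter VIII]), there is an $N$ with $H^1(X(N),\mathbb C)\ne0$. The boundary divisors have linearly independent classes in $H^2(\bar X(N),\mathbb C)$, since they are disjoint, of positive dimension, and have negative normal bundles. So the Gysin sequence gives $H^1(\bar X(N),\mathbb C)=H^1(X(N),\mathbb C)$. The assertion now follows from the Hodge decomposition.

b) Take the average over $X(N)$ of the pointwise inner product for the Bergman metric, with $N$ sufficiently divisible. This is independent of $N$ and is invariant, provided that it converges. Up to a constant, the integrand is $\alpha\wedge\bar\beta$ for $n$-forms and $\alpha\wedge\bar\beta\wedge\omega^{n-1}$ for $1$-forms, where $\omega$ is the Kähler form. The first of these is smooth on $\bar X(N)$. The second is integrable because $\omega$ has Poincaré growth along the boundary [Mu, §§1 and 3].

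c) The $G(F_v)$-invariant vectors form a closed subspace that is stable under $G(\mathbb A_f)$. If it is non-zero, then it contains a non-zero vector $\alpha$ that is fixed by some $K(N)$. The $K(N)$-fixed vectors of $\mathcal A^1$ are dense in those of the completion, and they form a finite dimensional space. So $\alpha\in\mathcal A^1$. This form is invariant under $G(F)\cap G(F_v)K(N)$. Since $\dim V\ge3$, the group $G(F_v)$ is non-compact, and so this intersection is dense in $\mathrm{SU}(n,1)$ by strong approximation. Thus $\alpha$ is invariant under $\mathrm{SU}(n,1)$. But the stabilizer of a point of $\mathbb B$ fixes no non-zero cotangent vector at that point. So $\alpha=0$, a contradiction. ∎

We now choose a non-zero form $\alpha\in\mathcal A^1$, fixed by $K(N_1)$, say. We also choose an odd prime $q\nmid N_1$ that splits completely in $E$, and at which $\Lambda$ is self-dual. For each place $v\mid q$ of $F$, we may identify $H(F_v)$ with $\mathrm{GL}_{n+1}(\mathbb Q_q)$ and $G(F_v)$ with $\mathcal G$, in such a way that the stabilizers of the lattice are the groups of $\mathbb Z_q$-points. Write $G(\mathbb A_f)=G_q\times G^q$, where $G_q=\prod_{v\mid q}G(F_v)$, and let $K_q\subset G_q$ be the product of the copies of $\mathcal K$. Let $\Delta_v$ be the operator $\Delta_0$ at the place $v$, and put
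$$\Delta=\prod_{v\mid q}\Delta_v.$$

For $N$ prime to $q$, let $\Gamma^q(N)=G(F)\cap G_qK(N)$. This group is dense in $G_q$, and so the Hecke algebra of $(\Gamma^q(N),\Gamma(N))$ is that of $(G_q,K_q)$. Hence $\Delta$ acts on $H^i(\Gamma(N),M)$ by the usual double coset operators, for every $\mathbb Z[1/q][\Gamma^q(N)]$-module $M$. This action is functorial in $M$ and commutes with connecting homomorphisms. For $M=\mathbb C$ it is compatible with the action on $\Gamma(N)$-invariant forms.

The next lemma uses the method of Hecke translates, as in the non-vanishing theorems for cup products of Clozel [Cl] and Venkataramana [Ve]; compare also the treatment of tensor products in [BS]. The feature we need is that the translates can be taken away from $q$. Let $\mu:(\mathcal A^1)^{\otimes n}\to\mathcal A^n$ denote the wedge product, defined on the algebraic tensor power.

**Lemma 4.2.** *For every non-zero $w\in(\mathcal A^1)^{\otimes n}$, there are $g_1,\dots,g_n\in G^q$ such that $\mu\bigl((g_1\otimes\dots\otimes g_n)w\bigr)\ne0$.*

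*Proof.* Suppose not. Choose a finite dimensional subspace $W\subset\mathcal A^1$ with $w\in W^{\otimes n}$, and an open subgroup $J\subset G_q$ that fixes $W$ pointwise. Let $D$ be the group of elements of $G(F)$ whose component in $G_q$ lies in $J$. An element of $D$ acts on $W$ in the same way as its component in $G^q$. So
$$\mu\bigl((h_1\otimes\dots\otimes h_n)w\bigr)=0\tag{$*$}$$
for all $h_1,\dots,h_n\in D$. By weak approximation, $D$ is dense in $\mathrm{SU}(n,1)$. So by continuity, $(*)$ holds as an identity of holomorphic forms on $\mathbb B$ for all $h_1,\dots,h_n\in\mathrm{SU}(n,1)$.

We may view $w$ as a non-zero section over $\mathbb B^n$ of the external tensor product of the $n$ cotangent bundles. Choose a point at which this section does not vanish, and move it to $(0,\dots,0)$ by an element of $\mathrm{SU}(n,1)^n$. This gives a non-zero tensor $\tau\in T^{\otimes n}$, where $T$ is the cotangent space of $\mathbb B$ at $0$. The stabilizer $P$ of $0$ acts irreducibly on $T$. So $P^n$ acts irreducibly on $T^{\otimes n}$, and the $P^n$-translates of $\tau$ span $T^{\otimes n}$. By $(*)$, all of these translates have image zero in $\bigwedge^nT$. This is impossible, since $\dim T=n$. ∎

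**Proposition 4.3.** *There are a level $N_0$ prime to $q$, homomorphisms $a_1,\dots,a_n:\Gamma(N_0)\to\mathbb Z$, and a finite set of primes $\Sigma_0$ containing $q$, with the following property. Let $x=a_1\cup\dots\cup a_n$. If $p\notin\Sigma_0$ and $r\ge1$, then no power of $\Delta$ kills $p^{r-1}x$ in $H^n(\Gamma(N_0),\mathbb Z/p^r)$.*

*Proof.* Let $G_q$ act diagonally on $(\mathcal A^1)^{\otimes n}$. The vector $\alpha^{\otimes n}$ is fixed by $K_q$. By Lemma 4.1 and Proposition 3.1, each $\Delta_v$ is injective on the $K_q$-fixed vectors. So $w=\Delta(\alpha^{\otimes n})$ is non-zero. Choose $g_1,\dots,g_n$ for $w$ as in Lemma 4.2, and put
$$\eta=g_1\alpha\wedge\dots\wedge g_n\alpha.$$
The map $\mu\circ(g_1\otimes\dots\otimes g_n)$ commutes with $G_q$, since the $g_i$ lie in $G^q$. Hence $\Delta\eta=\mu((g_1\otimes\dots\otimes g_n)w)\ne0$. Since $\Delta$ is symmetric for the inner product on $\mathcal A^n$, it follows that $\Delta^k\eta\ne0$ for all $k$.

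Each form $g_i\alpha$ is fixed by $K_q$ and by an open subgroup of $G^q$. So all of them are fixed by $\Gamma=\Gamma(N_0)$, for some $N_0$ prime to $q$. The classes of the forms $\Delta^k\eta$ in $H^n(\Gamma,\mathbb C)$ are then non-zero.

Let $A$ be the quotient of $H^n(\Gamma,\mathbb Z[1/q])$ by its torsion subgroup. This is a free $\mathbb Z[1/q]$-module of finite rank $b$. Since $H^1(\Gamma,\mathbb C)=\mathrm{Hom}(\Gamma,\mathbb Z)\otimes\mathbb C$, the class of $\eta$ is a complex linear combination of products $a_1\cup\dots\cup a_n$ with $a_i\in\mathrm{Hom}(\Gamma,\mathbb Z)$. So one such product $x$ satisfies $\Delta^bx\ne0$ in $A$. Let $\Sigma_0$ consist of $q$ and the finitely many other primes $p$ for which $\Delta^bx\in pA$.

Let $p\notin\Sigma_0$. The space $A/pA$ has dimension $b$, and $\Delta^b$ does not kill $x$ in it. Hence $\Delta^kx\notin pA$ for all $k$. Now $H^n(\Gamma,\mathbb Z[1/q])/p^r$ injects into $H^n(\Gamma,\mathbb Z/p^r)$. So if $\Delta^k$ killed $p^{r-1}x$ in the latter group, then $p^{r-1}\Delta^kx$ would lie in $p^rA$. Since $A$ is torsion-free, this would give $\Delta^kx\in pA$, a contradiction. ∎

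We next consider the classes that die in congruence covers. The group $\mathrm{Res}_{F/\mathbb Q}H$ and the ball form a Shimura datum of abelian type (see [GGP, §27]). Its Shimura varieties
$$\mathrm{Sh}(N)=H(F)\backslash\bigl(\mathbb B\times H(\mathbb A_f)/L(N)\bigr)$$
have dimension $n$. We rely on the following case of the theorem of Yang and Zhu. For earlier results of this kind on compact unitary Shimura varieties, see [Bo], [CS] and [Ko].

**Theorem 4.4.** [YZ, Theorem 1.5 and Example 1.3] *Let $N$ be prime to $q$, and let $p>n+1$ be a prime other than $q$. Let $\xi$ be an $\bar{\mathbb F}_p$-valued character of the spherical Hecke algebra of $\prod_{v\mid q}H(F_v)$. Assume that at each $v\mid q$, the Satake parameter of $\xi$ satisfies $z_i/z_j\ne q$ for all $i\ne j$. Then the localization $H^i(\mathrm{Sh}(N),\bar{\mathbb F}_p)_\xi$ vanishes for $i<n$.*

**Proposition 4.5.** *Let $N_0$ be prime to $q$, and let $p>n+1$ be a prime that does not divide the order of $\mathrm{SL}_{n+1}(\mathbb F_q)$. Let $N$ be any multiple of $N_0$, and let $r\ge1$. Then every element in the kernel of the restriction map*
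$$H^n(\Gamma(N_0),\mathbb Z/p^r)\to H^n(\Gamma(N),\mathbb Z/p^r)$$
*is killed by a power of $\Delta$.*

*Proof.* Put $R=\mathbb Z/p^r$, and write $N=N'q^e$ with $q\nmid N'$. The quotient $\Gamma(N')/\Gamma(N)$ embeds in a product of copies of $\mathrm{SL}_{n+1}(\mathbb Z/q^e)$, and so its order is prime to $p$. Hence restriction from $\Gamma(N')$ to $\Gamma(N)$ is injective on cohomology with coefficients in $R$. We may therefore assume that $N$ is prime to $q$.

The characters $\xi$ in Theorem 4.4 are exactly those with $\xi(\Delta)\ne0$. So for $i<n$, the operator $\Delta$ is nilpotent on the finite dimensional space $H^i(\mathrm{Sh}(N),\bar{\mathbb F}_p)$. The image of $\mathbb B\times\{1\}$ is a connected component of $\mathrm{Sh}(N)$. It is isomorphic to $X(N)$, because $H(F)\cap L(N)=\Gamma(N)$. The double cosets occurring in $\Delta$ have left coset representatives $g\in G_q$. For each such $g$ there is a $\gamma\in\Gamma^q(N)\cap gK(N)$, and then $[z,g]=[\gamma^{-1}z,1]$ in $\mathrm{Sh}(N)$. Thus restriction to $X(N)$ is surjective on cohomology and commutes with $\Delta$. It follows that $\Delta$ is nilpotent on $H^i(\Gamma(N),\mathbb F_p)$ for $i<n$. By induction on $r$, it is also nilpotent on $H^i(\Gamma(N),R)$ for $i<n$.

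Let $Q=\Gamma(N_0)/\Gamma(N)$. By strong approximation we also have $Q=\Gamma^q(N_0)/\Gamma^q(N)$. So $\Delta$ acts on $H^i(M):=H^i(\Gamma(N_0),M)$ for every finite $R[Q]$-module $M$. Let $I$ be the module of functions $Q\to R$. The Shapiro isomorphism $H^i(I)\cong H^i(\Gamma(N),R)$ commutes with $\Delta$, since the same coset representatives in $\Gamma^q(N)$ serve at both levels. So $\Delta$ is nilpotent on $H^i(I)$ for $i<n$.

We claim that $\Delta$ is nilpotent on $H^i(M)$ for all such $M$ and all $i<n$. Every $M$ embeds in $I^m$ for some $m$, and this gives an exact sequence
$$H^{i-1}(I^m/M)\to H^i(M)\to H^i(I)^m$$
compatible with $\Delta$. The first term is zero when $i=0$. So the claim follows by induction on $i$.

Finally, the restriction map in the statement is the map $H^n(R)\to H^n(I)$ induced by the inclusion of the constant functions. Its kernel is a quotient of $H^{n-1}(I/R)$, on which $\Delta$ is nilpotent by the claim. ∎

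## Section 5. Main results.

We keep the group $G=\mathrm{SU}(V)$ and its congruence kernel $C$ from Section 4. The first result concerns just the lattices.

**Theorem 5.1.** *Let $n\ge2$. Then there are a congruence subgroup $\Gamma\subset G(F)$, homomorphisms $a_1,\dots,a_n:\Gamma\to\mathbb Z$, and a finite set of primes $\Sigma$, with the following property. For every prime $p\notin\Sigma$, every $r\ge1$, and every congruence subgroup $\Gamma'\subset\Gamma$, the class $a_1\cup\dots\cup a_n$ has order $p^r$ in $H^n(\Gamma',\mathbb Z/p^r)$.*

*Proof.* Take $\Gamma=\Gamma(N_0)$ and $x=a_1\cup\dots\cup a_n$ as in Proposition 4.3. Let $\Sigma$ consist of $\Sigma_0$, the primes that are at most $n+1$, and the prime divisors of the order of $\mathrm{SL}_{n+1}(\mathbb F_q)$. The group $\Gamma'$ contains $\Gamma(N)$ for some multiple $N$ of $N_0$. If $p^{r-1}x$ vanished on $\Gamma'$, then it would vanish on $\Gamma(N)$. By Proposition 4.5 it would then be killed by a power of $\Delta$, contrary to Proposition 4.3. ∎

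Passing to the congruence kernel, we obtain:

**Theorem 5.2.** *Let $C$ be the congruence kernel of $G=\mathrm{SU}(V)$, where $V$ is a hermitian space over a CM field that has signature $(n,1)$ at one real place and is definite at the others.*

*a) If $n\ge2$, then for all but finitely many primes $p$, every open subgroup $U\subset C$ satisfies $\mathrm{cd}_p\,U\ge n$. In particular, no arithmetic subgroup of $G(F)$ has a projective congruence kernel.*

*b) If $n\ge2$, then for all but finitely many primes $p$, there is a surjection $C\to\mathbb F_p^2$ that does not lift to a homomorphism $C\to\mathrm{Heis}_p$.*

*c) The group $C$ is a free profinite group if and only if $n=1$.*

*Proof.* Let $n\ge2$, and take $a_1,\dots,a_n$ and $\Sigma$ as in Theorem 5.1. Let $p\notin\Sigma$; thus $p$ is odd. By Theorem 5.1 and Lemma 2.2, the class $a_1\cup\dots\cup a_n$ has order $p^r$ in $H^n(C,\mathbb Z/p^r)$ for every $r$. Parts (a) and (b) now follow from Lemma 2.1.

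Free profinite groups are projective, so (a) shows that $C$ is not free if $n\ge2$. If $n=1$, then the groups $\Gamma(N)$ are arithmetic lattices in $\mathrm{SU}(1,1)\cong\mathrm{SL}_2(\mathbb R)$, and $C\cong\hat F_\omega$ by [Me] and [Za1]. ∎

The same operator shows that there are infinitely many classes in degree $n$.

**Corollary 5.3.** *If $n\ge2$, then $H^n(C,\mathbb F_p)$ is infinite for all but finitely many primes $p$.*

*Proof.* Let $p\notin\Sigma$, and put $\mathbf H=\varinjlim_N H^n(\Gamma(N),\mathbb F_p)$. Conjugation gives an action of $G(F)$ on $\mathbf H$. As for $\mathcal A^k$, it extends to a smooth action of $G(\mathbb A_f)$, which is compatible with the Hecke operators at level $N_0$. Let $Y$ be the image of the natural map $H^n(C,\mathbb F_p)\to\mathbf H$. It consists of the classes that are inflated from finite quotients of the groups $\Gamma(N)$. So $Y$ is stable under $G(F)$, and hence under $G(\mathbb A_f)$. Moreover it contains the image of $x=a_1\cup\dots\cup a_n$.

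Suppose that $Y$ is finite. The group $G_q$ is generated by divisible subgroups, and so it acts trivially on $Y$. Since $\Delta$ acts as zero on the trivial representation, $\Delta x$ then vanishes on some $\Gamma(N)$. By Proposition 4.5, a power of $\Delta$ kills $x$ in $H^n(\Gamma(N_0),\mathbb F_p)$. This contradicts Proposition 4.3. ∎

*Remarks 5.4.* a) For example, the congruence kernel of the Picard modular group $\mathrm{SU}(2,1;\mathbb Z[i])$ is not free, and no open subgroup of it embeds in a free profinite group. The same holds for the cocompact lattice defined by the form $|z_1|^2+|z_2|^2-\sqrt2\,|z_3|^2$ over $\mathbb Q(\sqrt2,i)$.

b) The set $\Sigma$ depends on the form $\alpha$ and on the auxiliary prime $q$, and the proof gives no information about $\mathrm{cd}_p\,C$ for $p\in\Sigma$. Nor does it give an upper bound. It would be interesting to know whether $\mathrm{cd}_p\,C=n$ for every prime $p$.

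c) The proof uses the Shimura variety attached to $G$ in an essential way, through Theorem 4.4. For lattices in $\mathrm{SO}(n,1)$ with $n\ge3$ there is no such variety, and we do not know whether their congruence kernels are free.
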